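\documentclass{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\Ri}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}
\numberwithin{equation}{section}
\begin{document}
\title{Immortal Ricci flows on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\par The Ricci flow with surgery, constructed by Perelman in [P 1],
recognizes the three-sphere by destroying it: on a homotopy
3-sphere every solution becomes extinct in finite time [P 2],
[C-M]. To repeat this in a higher dimension one would have to get
through the singularities, and then to show that eventually nothing
is left. We prove that the second step fails in every dimension
$n\ge 5,$ already for the standard sphere, and for every notion of
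surgery that leaves smooth solutions alone.

\par {\bf Theorem.} {\it For every $n\ge 5$ there is a smooth
solution $g(t),\ 0\le t<\infty,$ to the Ricci flow on the standard
sphere $\Sp^n.$ As $t\to\infty,$ the metrics $(2t)^{-1}g(t)$
converge in the Gromov-Hausdorff sense to a K\"ahler-Einstein
orbifold of negative scalar curvature and of complex dimension
$[(n-1)/2];$ for each $n,$ infinitely many orbifolds occur as such
limits. If $n$ is odd, then $|Rm|\le Ct^{-1}.$ If $n$ is even, then
$\max|Rm|$ stays between two positive constants, and solutions with
the same properties exist on the connected sum of any number of
copies of $\Sp^2\times\Sp^{n-2}.$}

\par The odd dimensional case is the easy one, and may well be
known to experts. It rests on the fact that odd spheres are Seifert
fibered over K\"ahler-Einstein orbifolds of negative scalar
curvature, cf. [B-G-M]; the base expands and the fibers do not, as
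in the collapsing solutions studied in [L]. In even dimensions the
Euler characteristic forbids collapsing with bounded curvature.
Here we multiply the odd dimensional solution by a circle, and kill
that circle by a surgery, for which we use the riemannian
Schwarzschild metric. This metric is unstable [G-P-Y], and numerical
work [H-W] indicates that its perturbations either pinch off or keep
growing. We show that for suitable initial data the inserted piece
keeps its size forever, while the rest of the manifold expands.

\par The use of the Schwarzschild metric for a surgery on a short
circle goes back to Anderson [An]. Ricci flows containing Ricci-flat
ALE bubbles were built by Brendle and Kapouleas [B-K] and by Deruelle
and Ozuch [D-O]; for related recent constructions of Einstein
four-manifolds see [O], [K]. Lemma 1.2 below is a form of the
linearized uniqueness of static black holes, cf. [I-K]; our proof
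borrows from [Is], [A-M] the idea of using the level sets of the
static potential.

\par The result is a negative one, and its scope is much narrower
than that of [P 1]. We do not treat dimension four, and we say
nothing about generic initial data; our even dimensional solutions
are presumably unstable.

\section*{Notation and terminology}

\par A solution to the Ricci flow is called immortal if it is smooth
on a time interval of the form $[T,\infty).$

\par For any family of metrics $g(t)$ we write
$E=\partial_tg+2\Ri$ and $P=\partial_t-\triangle_L,$ where
$\triangle_Lh_{ij}=\triangle h_{ij}+2R_{ikjl}h_{kl}-R_{ik}h_{kj}
-R_{jk}h_{ki}.$ The word tensor means a symmetric 2-tensor. If $U$ is
a function and $(P+U)h=f,$ then wherever $h\neq 0$ we have
\begin{equation}
(\partial_t-\triangle+U)|h|\le C_0(|Rm|+|\partial_tg|)|h|+|f|,
\qquad C_0=C_0(n). \tag{$*$}
\end{equation}

\par A positive function $r(x,t)$ is called a scale for $g(t)$ if
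$$|\nabla^jRm|+|\nabla^j\partial_tg|\le C_jr^{-2-j},\qquad
|\nabla r|+r|\partial_tr|\le C.$$ No bound on the injectivity radius
is assumed. Given $(x,t),$ pull a tensor $h$ back by the exponential
map of $g(t)$ to the ball of radius $\kappa r(x,t)$ in the tangent
space at $x,$ where $\kappa>0$ is small and fixed. Consider its
components in these normal coordinates on the time interval
$[t-\kappa^2r^2,t],$ and rescale the independent variables
parabolically to unit size. For $h$ defined for $t\ge T$ and $j=0,2,$
we denote by $\|h\|_{j,c}$ the supremum of $r^c$ times the parabolic
H\"older $C^{j,1/2}$ norm of the components, over all these charts
intersected with $\{t\ge T\}.$ The interior Schauder estimates for
$P$ hold in these charts with uniform constants.

\par When we solve an equation with right hand side $f,$ given for
$t\ge T,$ we extend $f$ to earlier times by $f(t)=f(T).$ Thus only
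interior estimates will be needed. Right inverses are always linear.

\par Finally, $\chi$ is a fixed smooth function with values in
$[0,1],$ equal to one on $(-\infty,1]$ and to zero on $[2,\infty).$

\section{The Schwarzschild metric}

\par {\bf 1.1} Let $n\ge 6,\ p=n-3,\ b=p-\frac14.$ Then
\begin{equation} 1<b<p,\qquad 2b>n-1. \end{equation}
The Schwarzschild metric on $X=\R^2\times\Sp^{n-2}$ is
$$g_X=V^2d\tau^2+V^{-2}d\rho^2+\rho^2\ga,\qquad V^2=1-\rho^{-p},$$
where $\rho\ge 1,$ the coordinate $\tau$ has period $4\pi/p,$ and
$\ga$ is the metric of the unit sphere. It is complete and
Ricci-flat, and $Ve^{ip\tau/2}$ is a smooth coordinate, identifying
the first factor with the open unit disk. The end of $X$ is the
product of the $\tau$-circle and the set $\{w\in\R^{n-1}:\
\rho=|w|>1\}.$ There $g_X$ differs from the flat metric
$d\tau^2+|dw|^2$ by $O(\rho^{-p}),$ and each derivative gains a
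factor $\rho^{-1}.$ In particular, $\rho$ is a scale for $g_X.$

\par The group $O(2)\times O(n-1)$ acts on $X$ by isometries. Fix a
finite subgroup $G_0\subset O(n-1),$ which has no nonzero fixed
vector. In this section invariant means invariant under $O(2)\times
G_0.$

\par {\bf 1.2 Lemma.} {\it If $h$ is an invariant tensor on $X,$
such that $\triangle_Lh=0$ and $|h|\le C\rho^{-b},$ then $h=0.$}

\par {\it Proof.} By elliptic estimates, $|\nabla^jh|\le
C_j\rho^{-b-j}.$ Since $X$ is Ricci-flat, the trace and the
divergence of $h$ are annihilated by the rough laplacian. They tend
to zero at infinity, so they vanish by the maximum principle.
Therefore $h$ solves the linearized equation $\Ri'(h)=0.$ We first
show that $h$ is a Lie derivative of $g_X.$

\par A smooth $O(2)$-invariant tensor has the form
$$\alpha\,\big(dV^2+\tfrac{p^2}{4}V^2d\tau^2\big)+\beta\,V^2dV^2
+VdV\cdot\omega+\sigma,$$ where the functions $\alpha,\beta,$ the
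1-form $\omega$ and the tensor $\sigma$ on $\Sp^{n-2}$ depend
smoothly on the parameter $V^2.$ Subtracting from $h$ the Lie
derivative of $g_X$ along the smooth field
$$\frac{h_{\tau\tau}}{2V}\,\partial_V=
p^{-1}\rho^{p+1}h_{\tau\tau}\,\partial_{\rho},$$ we make $\alpha=0.$
Next we make $\omega=0,$ using a field tangent to the spheres, which
is found by integration with respect to $V^2.$ The resulting tensor
is
$$\tilde h=2\nu V^{-2}d\rho^2+\rho^2k,$$ where $\nu$ is a function
and $k=k(\rho)$ is a tensor on the sphere. Since $\alpha=0,$ the
function $\nu$ is a smooth multiple of $V^2,$ so it vanishes at
$\rho=1.$ The second field does not contribute to $\nu,$ and the
formula for the first one gives $\nu=O(\rho^{p-b}).$

\par The metrics $V^2d\tau^2+N^2d\rho^2+\ga_{\rho},$ where
$N=V^{-1}(1+\e\nu),\ \ga_{\rho}=\rho^2(\ga+\e k),$ are Ricci-flat to
first order in $\e.$ We compute to this order, denoting
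$\partial_{\rho}$ by a prime. The shape operator $S$ of a level set
of $\rho$ has the eigenvalue $V'(1-\e\nu)$ in the $\tau$ direction,
and on the sphere it equals
$$A=\frac{V}{\rho}(1-\e\nu)\,\mathrm{Id}+\frac{\e V}{2}k'.$$
The $\tau\tau$ component of the Einstein equation says that
$(N^{-1}V'\sqrt{\det\ga_{\rho}})'=0,$ that is
\begin{equation} \tr k'=2\nu'. \end{equation}
Hence the mean curvature is $H=H_0(1-\e\nu)+\e V\nu',$ where
$H_0=V'+(n-2)V/\rho.$ The normal component of the Einstein equation is
$$N^{-1}H'+|S|^2+N^{-1}\triangle_{\ga_{\rho}}N=0.$$ In its
linearization the terms with undifferentiated $\nu$ cancel, by the
same equation for $\e=0,$ and we are left with
$$V(V\nu')'-VH_0\nu'+\frac{2V^2}{\rho}\nu'
+\rho^{-2}\triangle_{\ga}\nu=0,$$ or
\begin{equation}
V^2\Big(\nu''-\frac{p-1}{\rho}\nu'\Big)+\rho^{-2}\triangle_{\ga}\nu=0.
\end{equation}
This equation is elliptic for $\rho>1,$ and $\rho^p$ is a solution.
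As $\nu=0$ for $\rho=1$ and $\nu=o(\rho^p),$ the maximum principle
gives $|\nu|\le\de\rho^p$ for every $\de>0.$ Thus $\nu=0.$

\par Now $k'$ is trace-free by (1.2), and divergence-free by the
Codazzi equation. The quantities $H$ and $|S|^2$ do not change to
first order, so by the Gauss equation $k$ is in the kernel of the
linearized scalar curvature of $\ga.$ Write $k(1)$ as the sum of a
transverse trace-free tensor, a Lie derivative of $\ga,$ and
$\psi\ga.$ Then $\triangle_{\ga}\psi+(n-2)\psi=0,$ so
$\psi\ga=-\mathrm{Hess}\,\psi$ is a Lie derivative too. After one
more correction, by a field on the sphere independent of $\rho,$ we
may assume that $k(\rho)$ is transverse and trace-free for all $\rho.$
The tangential equation $\Ri_{\ga_{\rho}}=N^{-1}A'+HA$ then becomes
$$V(Vk')'+VH_0k'=\rho^{-2}(-\triangle_{\ga}k+2k).$$ Therefore each
coefficient $c(\rho)$ in the expansion of $k$ in eigentensors of
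$\triangle_{\ga}$ is a smooth function on $X,$ satisfying
$\triangle_Xc=\mu\rho^{-2}c$ with $\mu\ge 2.$ Our corrections have not
changed the transverse trace-free part of the restriction of $h$ to
the spheres, so $c=O(\rho^{-b}).$ Hence $c=0,$ and $k=0.$

\par We have shown that $h=\Lie_Zg_X$ for a smooth $O(2)$-invariant
field $Z.$ By averaging we can make $Z$ invariant under $G_0.$ On the
end $Z=Z^i(w)\partial_i,$ and the identity $\nabla^2Z=Rm*Z+\nabla h*1$
gives
$$|\partial^2Z|\le C(\rho^{-p-2}|Z|+\rho^{-p-1}|\partial Z|
+\rho^{-b-1}).$$ Integrating along rays we see that $\partial Z$ is
bounded. Consequently $\partial^2Z=O(\rho^{-b-1})$ and
$Z=\Lambda w+v+O(\rho^{1-b})$ with a constant matrix $\Lambda$ and a
constant vector $v.$ The vector $v$ is fixed by $G_0,$ so $v=0.$ The
matrix is skew-symmetric since $h\to 0,$ so $\Lambda w$ is a Killing
field of $X,$ and we subtract it. Now $Z=O(\rho^{1-b}),$ and as $h$ is
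divergence-free,
$$\int_{\rho\le R}|h|^2=2\int_{\rho=R}h(Z,V\partial_{\rho})
=O(R^{n-1-2b}).$$ This tends to zero by (1.1).

\par {\bf 1.3 Lemma.} {\it On invariant tensors on $X\times[T,\infty)$
the operator $P$ has a right inverse $S_X,$ such that
$\|S_Xf\|_{2,b}\le C\|f\|_{0,b+2}.$ Here the scale is $\rho,$ and $C$
is independent of $T.$}

\par {\it Proof.} Since $|Rm|=o(\rho^{-2}),$ the Hardy inequality on
the end of $X$ shows that the positive spectrum of $\triangle_L$ on
invariant $L^2$ tensors consists of finitely many eigenvalues
$\lambda_i$ of finite multiplicity. The corresponding orthonormal
eigentensors $e_i$ decay exponentially, with their derivatives.

\par {\bf Claim.} {\it An invariant solution of $Ph=0$ on
$X\times(-\infty,0],$ which is orthogonal to all $e_i$ at each time
and satisfies $|h|\le C\rho^{-b},$ is zero.}

\par Indeed, by (1.1) the tensors $h(t)$ are bounded in $L^2,$ and by
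the uniqueness of bounded solutions
$h(t)=e^{(t-t')\triangle_L}h(t')$ for $t'<t.$ Letting $t'\to-\infty$
we see that the spectral projection of $h(t)$ to $(-\infty,-\de]$
vanishes for each $\de>0.$ Thus $\triangle_Lh(t)=0,$ and Lemma 1.2
applies.

\par Write $f=\sum c_i(t)e_i+f^{\perp}.$ For the first part we take
the solution
$$-\sum_i e_i\int_t^{\infty}e^{\lambda_i(t-t')}c_i(t')\,dt',$$ which
satisfies the required bound. So assume $f=f^{\perp}.$ Let $h$ be the
solution of $Ph=f$ with zero initial data at some time $t_-,$ bounded
on finite time intervals. It is orthogonal to the $e_i,$ and by $(*)$
the function $\rho^b|h|$ is bounded on finite time intervals. For
$0<c<p$ we have
$$(-\triangle-C_0|Rm|)\rho^{-c}=(c(p-c)+o(1))\rho^{-c-2}.$$ Apply the
maximum principle on $\{\rho\ge R\},$ with $R$ large and fixed, using
as a barrier a multiple of $\rho^{-b}$ plus an arbitrarily small
multiple of $\rho^{-1}.$ We get, for every $t,$
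\begin{equation}
\sup_{t'\le t}\rho^b|h|\le C\|f\|_{0,b+2}
+C\sup_{\rho\le R,\ t'\le t}|h|.
\end{equation}
The last supremum is at most $C\|f\|_{0,b+2},$ with $C$ independent of
$f,t_-,t.$ Otherwise, after normalizing and shifting time, we would
have a sequence of such solutions, extended by zero before their
initial times, for which the right hand sides tend to zero, while the
maximum of $|h|$ over $\{\rho\le R,\ t\le 0\}$ equals one and is
attained at $t=0.$ By (1.4) and local H\"older estimates a subsequence
would converge to a nonzero solution, contradicting the Claim.

\par Now let $t_-\to-\infty.$ Along a subsequence we get a solution on
$X\times\R,$ orthogonal to the $e_i,$ with $\rho^b|h|\le
C\|f\|_{0,b+2}.$ By the Claim such a solution is unique, so it depends
linearly on $f.$ The Schauder estimates complete the proof.

\section{Collapsing circle bundles}

\par {\bf 2.1} Let $\Sigma$ be a closed connected manifold of
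dimension $d+1$ with a locally free action of the circle
$\R/2\pi\mathbb{Z},$ generated by a field $\xi,$ and let $\eta$ be an
invariant 1-form with $\eta(\xi)=1.$ Assume that the quotient orbifold
$B$ has a metric $g_B$ with $\Ri=-g_B.$ Let $G$ be a finite group of
diffeomorphisms of $\Sigma,$ each of which preserves the pull-back of
$g_B$ and takes $(\xi,\eta)$ to $\pm(\xi,\eta).$ On
$Y=\Sigma\times\Sp^1$ consider the metrics
$$\hat g(t)=2t\,g_B+L^2\eta^2+d\tau^2,\qquad t\ge L^2.$$ They are
invariant under $G\times O(2),$ and from now on invariant refers to
this group. The constants below do not depend on $L.$

\par Over an orbifold chart of $B$ we can write $\eta=d\theta+A,$
where $A$ is a 1-form on the chart. Unwrap both circles and rescale
their coordinates. Then
\begin{equation}
(2t)^{-1}\hat g=g_B+(dv_1+\de A)^2+dv_2^2,\qquad \de=L/\sqrt{2t},
\end{equation}
which differs from the product $B\times\R^2$ by $O(\de)$ in every
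$C^j.$ Therefore $\sqrt t$ is a scale for $\hat g.$ As
$2t\,g_B+dv_1^2+dv_2^2$ is an exact solution to the Ricci flow, we
also get
\begin{equation} \|E(\hat g)\|_{0,3}\le CL. \end{equation}

\par {\bf 2.2 Lemma.} {\it There exist $a\in(0,\frac12)$ and
$C,T_0<\infty,$ such that for $T\ge T_0L^2$ the operator $P$ of
$\hat g$ has a right inverse $S_Y$ on invariant tensors on
$Y\times[T,\infty),$ with $\|S_Yf\|_{2,a}\le C\|f\|_{0,a+2}.$ Here the
scale is $\sqrt t.$ The same is true on $\Sigma,$ for the metrics
$2t\,g_B+L^2\eta^2.$}

\par {\it Proof.} The flow of $\xi$ is isometric, and averaging over
it commutes with $P$ and with $G\times O(2).$ So we can deal
separately with the tensors of zero average and with the tensors
preserved by $\xi.$

\par For a large constant $K$ solve $(P+K/t)h=f$ with zero data at
$t=T/2.$ By $(*),$ with the barrier $t^{-a/2},$ and the Schauder
estimates, $\|h\|_{2,a}\le C\|f\|_{0,a+2}.$ If $f$ has zero average,
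then so does $h.$ Since $|\xi|=L$ and $|\nabla\xi|\le CL^2/t,$ in this
case we have at each time $t\ge T$
$$\max|h|\le C\max|\Lie_{\xi}h|\le CLT^{-1/2}\,t^{-a/2}\|h\|_{2,a}.$$
By interpolation, $\|Kh/t\|_{0,a+2}\le C(LT^{-1/2})^{1/2}
\|f\|_{0,a+2}.$ Since $Ph=f-Kh/t,$ for large $T_0$ we get a right
inverse on the tensors of zero average by summing a geometric series.

\par The tensors preserved by $\xi$ and $\partial_{\tau}$ can be
identified with sections of the orbifold bundle
$\mathrm{Sym}^2(T^*B\oplus\R^2),$ by taking components in the coframe
formed by $L\eta,\ d\tau$ and $\sqrt{2t}$ times an orthonormal coframe
of $g_B.$ This identification preserves pointwise norms. Put
$u=\frac12\log t,$ so that $t^{-a/2}=e^{-au}.$ By (2.1) the operator
$2tP$ takes the form
$$\partial_u-\mathcal{A}+\mathcal{R}.$$ Here $\mathcal{R}$ has order
at most two, and its coefficients are $O(\de),$ with all derivatives.
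The operator $\mathcal{A}$ is the Lichnerowicz laplacian of
$B\times\R^2$ on tensors independent of $v_1,v_2,$ minus the
endomorphism that multiplies each component by the number of its
indices tangent to $B.$ It is elliptic, self-adjoint and independent
of $u$ and $L,$ so its spectrum is discrete and bounded above. Choose
$a\in(0,\frac12)$ such that $-a$ is not an eigenvalue, and let
$\Pi_{\pm}$ be the projections to the positive and negative spectral
subspaces of $\mathcal{A}+a.$ For bounded $F$ the formula
$$\int_{-\infty}^ue^{(u-u')(\mathcal{A}+a)}\Pi_-F(u')\,du'
-\int_u^{\infty}e^{(u-u')(\mathcal{A}+a)}\Pi_+F(u')\,du'$$ gives a
bounded solution $\Phi$ of $(\partial_u-\mathcal{A}-a)\Phi=F.$ Indeed,
$\Pi_+$ has finite rank, and on the range of $\Pi_-$ the semigroup
decays exponentially in $L^2,$ hence in $C^0.$ Multiplying by
$e^{-au}$ and using the Schauder estimates we obtain a bounded right
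inverse for $\partial_u-\mathcal{A}$ in our norms. For large $T_0$ the
term $\mathcal{R}$ is a small perturbation. On $\Sigma$ the proof is
the same, with $\tau$ omitted.

\par We fix this value of $a$ for the rest of the argument.

\section{Surgery on short circles}

\par {\bf 3.1} In addition to the assumptions of 2.1, suppose that
$d\ge 4,$ so that $n=d+2\ge 6,$ and that the following condition
holds.

\par (symmetry) There are $J\ge 1$ points $x_1,\dots,x_J,$ equally
spaced on one orbit of $\xi,$ which are permuted transitively by $G,$
and the stabilizer of $x_1$ fixes no nonzero vector of
$T_{x_1}\Sigma.$

\par Let $\Sigma_J$ be $\Sigma$ with $J$ disjoint open balls removed,
and let
$$M=\partial(\Sigma_J\times\mathbb{D}^2)=
(\Sigma_J\times\Sp^1)\cup(\partial\Sigma_J\times\mathbb{D}^2)$$ be the
result of surgery on the circles $\{x_i\}\times\Sp^1$ in $Y.$ We take
the period of $\tau$ to be $4\pi/p,$ as in 1.1. Our approximate
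solution on $M$ depends on a large number $D,$ the radius at which the
surgery is done, and is defined for $t\ge T/2.$ The time $T$ is chosen
after $D,$ as large as needed. The constants $C$ depend on neither.

\par {\bf 3.2} For small $z\in\ker\eta\subset T_{x_1}\Sigma$ and
$\theta\in\R,$ move the point $\exp_{x_1}z$ for time $\theta$ along
$\xi;$ the exponential map is that of $g_B+\eta^2.$ This defines a
covering of a tube around the orbit of $x_1$ by
$\{|z|<\e_0\}\times\R.$ The deck group is generated by the shift of
$\theta$ by the period $\theta_0$ of that orbit, composed with an
orthogonal map of $z.$ In these coordinates $g_B=g_{ij}(z)dz^idz^j$
and $\eta=d\theta+A_i(z)dz^i,$ with $g_{ij}(0)=\de_{ij}$ and
$A_i(0)=0.$

\par Choose $L$ so that the distance $\ell=L\theta_0/J$ between
consecutive points $x_i$ along the orbit equals $D^2.$ In the
coordinates $y=\sqrt{2t}\,z,\ s=L\theta$ we have
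\begin{equation}
\hat g=|dy|^2+ds^2+d\tau^2+O(|y|/\sqrt t),
\end{equation}
and the space derivatives of order $j\ge 1$ of the coefficients are
$O(t^{-j/2}).$ Near $x_1$ put $w=(y,s)\in\R^{n-1}$ and $\rho=|w|;$
near the other $x_i$ do the same after shifting $s.$ The sets
$\{\rho\le 5D\}$ are embedded and disjoint. The elements of $G$ act on
the coordinates $w$ by orthogonal maps, and the stabilizer of $x_1$
gives a group $G_0$ as in 1.1.

\par At time $t$ remove from $Y$ the sets $\{\rho\le D/2\},$ and attach
$J$ copies of $\{\rho<5D\}\subset X,$ identifying the points with the
same $(w,\tau).$ On the resulting manifold define
$$g=\chi(\rho/D)\,g_X+(1-\chi(\rho/D))\,\hat g.$$ The gluing depends on
$t,$ and the two time vector fields differ on the overlap:
$\partial_t^Y=\partial_t^X+(2t)^{-1}y^i\partial_{y^i}.$ We use the flow
of $\chi(\rho/D)\partial_t^X+(1-\chi(\rho/D))\partial_t^Y$ to identify
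all the time slices with $M.$ This gives an invariant family $g(t)$ on
$M,$ which is the static metric $g_X$ on $\{\rho\le D\}$ and is
$\hat g(t)$ outside $\{\rho<2D\}.$

\par {\bf 3.3} On the tube consider the invariant function
$$q=|y|^2+\varphi(s),\qquad
\varphi(s)=\frac{\ell^2}{\pi^2}\sin^2\frac{\pi s}{\ell}.$$ The same
formula defines $q$ on the attached pieces for $\rho\ge 2,$ where
$q=\rho^2(1+O(D^{-2})).$ Put $r=\rho$ on $\{\rho\le 2\},$ put
$r=\sqrt q$ between $\{\rho=3\}$ and $\{|z|=\e_0/2\},$ and put
$r=\sqrt t$ outside the tube. In the two remaining zones interpolate by
fixed cutoff functions of $\rho$ and $|z|.$ Then
\begin{equation}
1\le r\le C\sqrt t,\qquad |\nabla r|+r|\nabla^2r|\le C,\qquad
|\partial_tr|\le Cr/t.
\end{equation}
On the annuli $D\le\rho\le 2D,$ as $t\to\infty$ with $D$ fixed, the
metric $g$ converges smoothly, in the coordinates $(w,\tau),$ to a
static metric, which is $O(D^{-p})$-close to the flat one on the scale
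$D.$ Moreover, $\partial_tg=O(t^{-1})$ there. Together with 1.1 and 2.1
this shows that for large $T$
\begin{equation}
|\nabla^jRm|+|\nabla^j\partial_tg|\le C_jr^{-j}(r^{-p-2}+t^{-1}).
\end{equation}
So $r$ is a scale for $g,$ and we use it to define the norms on $M.$

\par The error $E(g)$ vanishes on $\{\rho\le D\}.$ On the annuli it is
$O(D^{-p-2}),$ with the corresponding bounds on derivatives. By (2.2),
the rest of $M$ contributes at most $CLT^{(a-1)/2}$ to
$\|E\|_{0,a+2}.$ Hence, for large $T,$
\begin{equation} \|E(g)\|_{0,a+2}\le CD^{a-p}. \end{equation}

\par {\bf 3.4 Claim.} {\it There exist $R_0<\infty$ and $\e>0,$
independent of $D$ and $T,$ such that on the set
$R_0\le r\le\e\sqrt t$ we have}
\begin{equation}
\big(\partial_t-\triangle-C_0(|Rm|+|\partial_tg|)\big)\,r^{-a}\ge
\frac a4\,r^{-a-2}.
\end{equation}

\par Indeed, on this set $r=\sqrt q.$ Since $\varphi''\ge-2$ and
$\varphi'^2\le 4\varphi,$ in the flat metric we have
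$\triangle q\ge 2d-2$ and $|\nabla q|^2\le 4q.$ Thus in that metric
$$-\triangle r^{-a}=\frac a2\,r^{-a-2}\Big(\triangle q-
\big(\tfrac a2+1\big)\frac{|\nabla q|^2}{q}\Big)\ge
\frac a2\,(2d-6-2a)\,r^{-a-2}\ge\frac a2\,r^{-a-2},$$ because $d\ge 4$
and $a<\frac12.$ By 1.1 and (3.1)--(3.3), the passage from the flat
metric to $g,$ and the other terms in (3.5), change this by at most
$C(r^{-p}+r/\sqrt t)\,r^{-a-2}.$

\section{Construction of the exact solution}

\par {\bf 4.1 Lemma.} {\it If $D$ is large and $T\ge T(D),$ then the
operator $P$ of $g$ has a right inverse $S_M$ on invariant tensors on
$M\times[T,\infty),$ such that $\|S_Mf\|_{2,a}\le C\|f\|_{0,a+2},$
with $C$ independent of $D$ and $T.$}

\par {\it Proof.} Let $\|f\|_{0,a+2}=1.$ Define the potentials
$$U_1=Kr^{-2}\chi(r/R_0),\qquad
U_2=Kr^{-2}\Big(1-\chi\Big(\frac{2r}{\e\sqrt t}\Big)\Big).$$ By (3.2)
and (3.3), the left hand side of (3.5) is at least $-Cr^{-a-2}$
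everywhere. So for a large constant $K$ the inequality (3.5) holds on
the whole of $M,$ once we add $U_1+U_2$ to the operator. Solve
$(P+U_1+U_2)h_0=f$ with zero data at $t=T/2.$ By $(*)$ and the maximum
principle $|h_0|\le Cr^{-a},$ whence $\|h_0\|_{2,a}\le C.$ We have
$$f-Ph_0=f_1+f_2,\qquad f_i=U_ih_0.$$

\par The tensor $f_1$ is supported in $\{r\le 2R_0\}.$ This is a
bounded part of each attached piece, contained in $\{\rho\le D/2\}.$
Therefore $f_1$ has bounded norm $\|\cdot\|_{0,b+2}$ on $X.$ Put
$h_1=\chi(2\rho/D)\,S_Xf_1$ on the first piece, and transport it to the
others by $G.$ On the support of $h_1$ the metric is $g_X,$ so by
Lemma 1.3 we have $\|h_1\|_{2,a}\le C.$ The difference $Ph_1-f_1$ comes
from the derivatives of the cutoff function. It is supported in
$\{D/2\le\rho\le D\},$ where it is $O(D^{-b-2}).$ Thus
$$\|Ph_1-f_1\|_{0,a+2}\le CD^{a-b}.$$

\par The tensor $f_2$ is supported in $\{r\ge\e\sqrt t/2\}.$ For large
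$T$ this set is disjoint from $\{\rho\le 5D\},$ and on it the scales
$r$ and $\sqrt t$ are comparable. So we can regard $f_2$ as a tensor on
$Y$ with bounded norm $\|\cdot\|_{0,a+2}.$ Put
$h_2=(1-\chi(\rho/2D))\,S_Yf_2.$ On its support $g=\hat g.$ Since
$r\le C\sqrt t,$ Lemma 2.2 gives $\|h_2\|_{2,a}\le C$ on $M.$ The
difference $Ph_2-f_2$ is supported in $\{2D\le\rho\le 4D\},$ where it
is $O(t^{-a/2}D^{-2}).$ Thus
$$\|Ph_2-f_2\|_{0,a+2}\le C(D/\sqrt T)^a.$$

\par We have found a uniformly bounded linear map $f\mapsto
h_0+h_1+h_2,$ whose composition with $P$ differs from the identity by
at most $C(D^{a-b}+(D/\sqrt T)^a).$ Choose first $D$ and then $T$ to
make this less than $\frac12,$ and sum the geometric series.

\par {\bf 4.2 Proposition.} {\it (a) Under the assumptions of 2.1, the
manifold $\Sigma$ carries an immortal solution to the Ricci flow with
$|Rm|\le Ct^{-1}.$
\par (b) Under the assumptions of 3.1, the manifold
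$M=\partial(\Sigma_J\times\mathbb{D}^2)$ carries an immortal solution,
for which $\max|Rm|$ stays between two positive constants.
\par In both cases the solution, scaled with factor $(2t)^{-1},$
converges to $(B,g_B)$ in the Gromov-Hausdorff sense as $t\to\infty.$}

\par {\it Proof.} (b) We look for a solution $\tilde g=g+h$ of the
Ricci-DeTurck equation
$$\partial_t\tilde g=-2\Ri(\tilde g)+\Lie_W\tilde g,\qquad
W^k=\tilde g^{ij}\big(\Gamma_{ij}^k(\tilde g)-\Gamma_{ij}^k(g)\big).$$
The linearization of the right hand side at $h=0$ is $\triangle_L,$ so
the equation reads
$$Ph=-E(g)+Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+Rm*h*h,$$
where the coefficients of the contractions are smooth functions of
$h.$ Since $r\ge 1$ and $r$ is a scale, for $h,h'$ of small norm we
have
$$\|Q(h)-Q(h')\|_{0,a+2}\le C(\|h\|_{2,a}+\|h'\|_{2,a})
\|h-h'\|_{2,a}.$$ Also, $Q$ takes invariant tensors to invariant
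tensors. By (3.4) and Lemma 4.1, for large $D$ and $T\ge T(D)$ the map
$h\mapsto S_M(-E(g)+Q(h))$ is a contraction of a ball of radius
$CD^{a-p}$ in the space of invariant tensors with the norm
$\|\cdot\|_{2,a}.$ Let $h$ be its fixed point. Then
\begin{equation} |h|+r|\nabla h|+r^2|\nabla^2h|\le CD^{a-p}r^{-a}
\end{equation}
for all $t\ge T.$ So $\tilde g$ is a metric, and by parabolic
regularity it is smooth for $t>T.$ Since $M$ is closed, the flow of
$-W$ exists on $[T+1,\infty),$ and pulling $\tilde g$ back by it we get
an immortal solution to the Ricci flow.

\par By (3.3) and (4.1), the curvature of $\tilde g$ is at most
$Cr^{-2}\le C.$ On $\{\rho\le 2\}$ the metric $\tilde g$ stays
$C^2$-close to $g_X,$ which is not flat; this gives the lower bound.
Finally, fix a small $\e'>0.$ For large $t$ the set
$\{r\le\e'\sqrt t\}$ has diameter at most $C\e'\sqrt t.$ On its
complement $g=\hat g,$ and $h\to 0$ uniformly by (4.1). Since
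$(Y,(2t)^{-1}\hat g)$ converges to $B,$ so does
$(M,(2t)^{-1}\tilde g).$

\par (a) Apply the same fixed point argument to $2t\,g_B+\eta^2$ on
$\Sigma,$ with the scale $\sqrt t$ and the right inverse from Lemma
2.2. By (2.2), the norm $\|E\|_{0,a+2}$ is at most $CT^{(a-1)/2},$
which is small for large $T.$

\section{Spheres}

\par {\bf 5.1} Let $m\ge 2,$ and let $a_0,\dots,a_{m+1}$ be pairwise
coprime odd integers greater than one, with $\sum a_i^{-1}<1.$ Consider
the Brieskorn manifold
$$\Sigma=\{z\in\mathbb{C}^{m+2}:\ \textstyle\sum z_i^{a_i}=0,\ |z|=1\}$$
of dimension $2m+1.$ The circle acts on it locally freely, with weight
$a_0\cdots a_{m+1}/a_i$ on $z_i.$ We use the following known facts.

\par (1) The quotient $B$ is a complex orbifold of dimension $m,$ and
the condition $\sum a_i^{-1}<1$ means that its orbifold canonical
bundle is ample. By the orbifold version of the Aubin-Yau theorem, $B$
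has a unique K\"ahler metric with $\Ri=-g_B;$ see [E], [B-G-M]. By
uniqueness, this metric is preserved by all holomorphic and
antiholomorphic automorphisms of $B.$

\par (2) The manifold $\Sigma$ is a homotopy sphere, which bounds a
parallelizable manifold, the Milnor fiber [Br]. If $m$ is even, then
$\Sigma$ is standard whenever the characteristic polynomial of the
monodromy takes at $-1$ a value congruent to $\pm 1$ modulo 8. If $m$
is odd, then $\Sigma$ is standard whenever the signature of the Milnor
fiber is divisible by $8|bP_{2m+2}|,$ where $bP_{2m+2}$ is the finite
group of homotopy spheres bounding parallelizable manifolds. The
eigenvalues of the monodromy are $\exp(2\pi\sqrt{-1}\sum k_i/a_i),$
where $0<k_i<a_i,$ and up to sign the signature is
\begin{equation}
\sum_{0<k_i<a_i}(-1)^{[\sum k_i/a_i]}.
\end{equation}

\par {\bf 5.2 Claim.} {\it For any distinct primes
$a_0,\dots,a_m>m+2$ one can choose $a_{m+1}$ so that the conditions of
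5.1 hold and $\Sigma$ is diffeomorphic to $\Sp^{2m+1}.$}

\par Indeed, let $A=a_0\cdots a_m$ and $a_{m+1}=1+\mu A,$ where $\mu$
is positive and even. The conditions of 5.1 are clear. The eigenvalues
of the monodromy are roots of unity of odd order greater than one. The
cyclotomic polynomials of such orders equal one at $-1,$ and this
settles the case of even $m.$ For odd $m,$ fix $k_0,\dots,k_m$ in
(5.1). The sign of a term then depends only on which of the intervals
$(j/A,(j+1)/A),\ 0\le j<A,$ contains $k_{m+1}/a_{m+1}.$ Each of these
intervals contains exactly $\mu$ such fractions, namely those with
$j\mu<k_{m+1}\le(j+1)\mu.$ Hence the signature is divisible by $\mu,$
and we can take $\mu=8|bP_{2m+2}|.$

\par {\bf 5.3} {\it Proof of the theorem.} Take $\Sigma=\Sp^{2m+1}$ as
in 5.2, and let $\eta$ be the form $\mathrm{Im}\sum\bar z_idz_i,$
divided by its value on $\xi.$ For $n=2m+1$ apply Proposition 4.2(a),
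with trivial $G.$

\par Let $n=2m+2,$ so that $d=2m\ge 4,$ and fix $J\ge 1.$ Since $a_1$
is odd, $\Sigma$ contains a real point $x_1=(z_0,z_1,0,\dots,0).$ Let
$G$ be generated by the multiplications of $z_i$ by the $a_i$-th roots
of unity for $i\ge 2,$ by the complex conjugation, and by an element of
the circle which moves $x_1$ by $1/J$ of its orbit. This group is
finite. It preserves $g_B$ by 5.1(1), and it takes $(\xi,\eta)$ to
$\pm(\xi,\eta).$ The multiplications fix the $\xi$-orbit of $x_1$
pointwise, and the conjugation reflects this orbit about $x_1.$ So
$Gx_1$ consists of $J$ equally spaced points.

\par We have $T_{x_1}\Sigma=\R\xi\oplus\mathbb{C}^m,$ where the second
summand has coordinates $z_2,\dots,z_{m+1}.$ A vector fixed by the
multiplications lies in the first summand, and the conjugation
reverses $\xi.$ Thus the symmetry condition of 3.1 holds, and
Proposition 4.2(b) gives an immortal solution on
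$\partial(\Sigma_J\times\mathbb{D}^2).$ For $J=1$ the manifold
$\Sigma_J$ is a ball, and we get the standard $\Sp^n.$ In general
$\Sigma_J\times\mathbb{D}^2$ is the boundary connected sum of $J-1$
copies of $\Sp^{n-2}\times\mathbb{D}^3,$ and we get the connected sum
of $J-1$ copies of $\Sp^2\times\Sp^{n-2}.$

\par Shifting the initial time to zero does not affect the limit of
$(2t)^{-1}g(t).$ The local group of $B$ at the image of $x_1$ has order
$a_2\cdots a_{m+1},$ and the volume density of $B$ at that point is the
reciprocal of this number. It can be made arbitrarily small by the
choice of primes in 5.2. Therefore infinitely many non-isometric limits
occur in each dimension, and the theorem is proved.

\section*{References}

\par [P 1] G.Perelman Ricci flow with surgery on three-manifolds.
arXiv:math/0303109.
\par [P 2] G.Perelman Finite extinction time for the solutions to the
Ricci flow on certain three-manifolds. arXiv:math/0307245.
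\par [A-M] V.Agostiniani, L.Mazzieri On the geometry of the level sets
of bounded static potentials. Commun. Math. Phys. 355 (2017), 261-301.
\par [An] M.T.Anderson Hausdorff perturbations of Ricci-flat manifolds
and the splitting theorem. Duke Math. Jour. 68 (1992), 67-82.
\par [B-G-M] C.P.Boyer, K.Galicki, P.Matzeu On eta-Einstein Sasakian
geometry. Commun. Math. Phys. 262 (2006), 177-208.
\par [B-K] S.Brendle, N.Kapouleas Gluing Eguchi-Hanson metrics and a
question of Page. Commun. Pure Appl. Math. 70 (2017), 1366-1401.
\par [Br] E.Brieskorn Beispiele zur Differentialtopologie von
Singularit\"aten. Invent. Math. 2 (1966), 1-14.
\par [C-M] T.H.Colding, W.P.Minicozzi Estimates for the extinction time
for the Ricci flow on certain 3-manifolds and a question of Perelman.
Jour. Amer. Math. Soc. 18 (2005), 561-569.
\par [D-O] A.Deruelle, T.Ozuch Orbifold singularity formation along
ancient and immortal Ricci flows. Preprint (2024).
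\par [E] A.El Kacimi-Alaoui Op\'erateurs transversalement elliptiques
sur un feuilletage riemannien et applications. Compositio Math. 73
(1990), 57-106.
\par [G-P-Y] D.J.Gross, M.J.Perry, L.G.Yaffe Instability of flat space
at finite temperature. Phys. Rev. D 25 (1982), 330-355.
\par [H-W] M.Headrick, T.Wiseman Ricci flow and black holes. Class.
Quantum Grav. 23 (2006), 6683-6707.
\par [I-K] A.Ishibashi, H.Kodama Stability of higher-dimensional
Schwarzschild black holes. arXiv:hep-th/0305185.
\par [Is] W.Israel Event horizons in static vacuum space-times. Phys.
Rev. 164 (1967), 1776-1779.
\par [K] Einstein metrics on the four-sphere from Kerr.
arXiv:2612.45232.
\par [L] J.Lott Dimensional reduction and the long-time behavior of
Ricci flow. Comment. Math. Helv. 85 (2010), 485-534.
\par [O] T.Ozuch Positive Einstein metrics on infinitely many
four-manifolds. arXiv:2610.08052.

\end{document}
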